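\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\ls}{\mathsf s}
\newcommand{\lw}{\mathsf w}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Non-separable Fibonacci quasicrystals]{Zero measure Cantor spectrum for non-separable Fibonacci quasicrystals in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
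We consider Schr\"odinger operators on $\Z^d$, $d\ge2$, whose potential is a general function of the tile type in the $d$-dimensional Fibonacci tiling. At large coupling $\lambda$, and outside a set of potential values and hopping amplitudes of measure at most $\lambda^{-\kappa}$, we prove that the spectrum is a Cantor set of zero Lebesgue measure and is purely singular continuous for every tiling in the hull. We also find the asymptotics of its dimension and show that transport is subdiffusive. The spectral statements hold as well, in bounded energy windows, for Kirchhoff Laplacians on $d$-dimensional Fibonacci comb graphs. Such results were previously available for these tilings when the variables separate. Our proof is a convergent renormalization scheme, under which the terms that obstruct separation decay geometrically.
\end{abstract}

\maketitle

\section{Introduction and main results}

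The subject of this paper is zero measure Cantor spectrum for quasicrystals of dimension $d\ge2$ in which the variables do not separate.

In one dimension the phenomenon is well understood. It was proved for the Fibonacci Hamiltonian in \cite{Sut89}, for Sturmian potentials in \cite{BIST89}, and under Boshernitzan's condition in \cite{DL06}. For metric graphs it was obtained in \cite{DFS20} by a symmetry reduction. Band and Sofer \cite{BS26} recently removed the need for symmetry, for chains of tiles joined at single vertices, and proposed graphs with a more complicated geometry as the next object of study. All these proofs rest on $2\times2$ transfer matrices and Kotani theory.

Neither tool exists in higher dimensions. Rigorous work on quasicrystals has therefore concentrated on separable models, whose spectrum is a sum of one-dimensional spectra; see the discussion in \cite{DGS15}. The separable square Fibonacci Hamiltonian has zero measure Cantor spectrum at large coupling, as a consequence of \cite{DEGT08}, while at small coupling its spectrum is an interval \cite{DG11}. Further separable results are in \cite{DGS15,DG16,DFG19}. For the Penrose and Ammann--Beenker tilings one knows compactly supported eigenfunctions \cite{DEFM}, and the size of the Penrose spectrum has been studied computationally \cite{CEF}. Cantor spectrum without separation of variables is known for certain limit-periodic potentials \cite{Pos83} and for generic monotone quasiperiodic potentials \cite{KPS26}. Those potentials take infinitely many values, and the operators have pure point spectrum.

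We treat the $d$-dimensional Fibonacci tiling with an independent potential value, or an independent decoration, for each of its $2^d$ tiles. For most parameters at large coupling we determine the topology of the spectrum, its asymptotic dimension and the spectral type (Theorems \ref{thm:main} and \ref{thm:comb}). We know of no earlier result of this kind for these operators in the non-separable case.

The proof starts from the decimation of the Fibonacci chain into ``atoms'' and ``molecules'', introduced at leading order in perturbation theory by Niu and Nori \cite{NN86} and by Kalugin, Kitaev and Levitov \cite{KKL86}; see \cite{SB90} for a formal scheme of this type in the plane. We turn it into an exact map on a Banach algebra of local operators, and control all its iterates by the trace map invariant of \cite{KKT83}. The main new point concerns terms that involve two or more variables. Such a term shrinks whenever any one of its variables is decimated, so it decays faster than the separable part. Thus the variables separate asymptotically, at small energy scales. Resonances between different directions produce small denominators, which we avoid by excluding parameters, as in KAM theory.

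The next subsections define the models and state the results. Section \ref{sec:alg} introduces the algebra and the decimation estimates. Section \ref{sec:1d} renormalizes a single chain. Section \ref{sec:kam} contains the multidimensional iteration, and Section \ref{sec:proof} deduces the main theorems from it. Section \ref{sec:ex} looks at the planar case and at the limits of the method.

\subsection{Dynamics}
Let $\Omega\subset\{\la,\lb\}^{\Z}$ be the Fibonacci subshift, generated by $\la\mapsto\la\lb$, $\lb\mapsto\la$. It is minimal. With $m(\la)=1$ and $m(\lb)=2$, its standard self-similarity reads as follows.
\begin{itemize}
\item[(F)] In an element of $\Omega$, consecutive occurrences of a letter $c$ are $m(c)$ or $m(c)+1$ apart. Writing $\lb$ for each short gap and $\la$ for each long gap gives an element of $\Omega$, and every element arises in this way.
\end{itemize}
The $d$-dimensional Fibonacci tilings are the elements $\omega=(\omega^1,\dots,\omega^d)$ of $\Omega^d$. The tile at $x\in\Z^d$ has the type
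\[
\omega(x)=(\omega^1_{x_1},\dots,\omega^d_{x_d})\in\A:=\{\la,\lb\}^d.
\]
By minimality, the spectra of the operators below do not depend on $\omega$.

\subsection{Discrete operators}
Let $\Delta_j\psi(x)=\psi(x+e_j)+\psi(x-e_j)$. For $t\in\R^d$, $f\in\R^{\A}$ and $\lambda>0$ define, on $\ell^2(\Z^d)$,
\begin{equation}\label{eq:H}
H_\omega=\sum_{j=1}^d t_j\Delta_j+\lambda f(\omega(x)).
\end{equation}
The separable potentials $f(c)=\sum_jf_j(c_j)$ form a subspace of dimension $d+1$ in the $2^d$-dimensional space $\R^\A$.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $\delta>0$. Let $\mathcal P$ be a compact set of pairs $(t,f)$ with all $t_j\neq0$ and $f$ injective. There are $\kappa,C>0$ such that, for every sufficiently large $\lambda$, the following holds for all $(t,f)\in\mathcal P$ outside a set of Lebesgue measure at most $\lambda^{-\kappa}$, and for all $\omega\in\Omega^d$.
\begin{enumerate}
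\item The spectrum $\Sigma$ of $H_\omega$ is a Cantor set of zero Lebesgue measure.
\item Its Hausdorff and upper box dimensions satisfy
\begin{equation}\label{eq:dim}
(1-\delta)\frac{d\log(1+\sqrt2)}{\log\lambda}\le\dim_H\Sigma\le\overline{\dim}_B\Sigma\le(1+\delta)\frac{d\log(1+\sqrt2)}{\log\lambda}.
\end{equation}
\item $H_\omega$ has purely singular continuous spectrum.
\item $\big\|\,|x|\,e^{-iTH_\omega}\delta_0\big\|\le C(1+|T|)^{C/\log\lambda}$ for all $T\in\R$.
\end{enumerate}
\end{thm}

The function $f$ need not be close to a separable one. The constant in \eqref{eq:dim} is $d$ times the one-dimensional constant of \cite{DEGT08}.

\subsection{Metric graphs}
The following graphs are the $d$-dimensional versions of the Fibonacci comb of \cite{BS26}.

\begin{defn}[Fibonacci comb]
Let $\ell\in\R_+^d$ and $L\in\R_+^\A$, and let $\lambda\ge2$ be an integer. Give length $\ell_j$ to the edges of $\Z^d$ in direction $j$. At each vertex $x$ attach $\lambda$ dangling edges of length $L_{\omega(x)}$. The resulting metric graph is $\Gamma_\omega$. Its Kirchhoff Laplacian $H(\Gamma_\omega)$ acts as $-d^2/dx^2$ on functions that are continuous and whose outgoing derivatives sum to zero at every vertex.
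\end{defn}

Fix a compact interval $\mathcal I\subset(0,\infty)$ and consider the finite sets
\[
Z=\{k^2\in\mathcal I:\sin kL_c=0\text{ for some }c\},\qquad
F=\{k^2\in\mathcal I:\cos kL_c=0\text{ for some }c\}.
\]
We call $(\ell,L)$ \emph{regular} if
\begin{itemize}
\item $\sin k\ell_j\ne0$ for all $k^2\in\mathcal I$ and all $j$;
\item $Z$ is nonempty and lies in the interior of $\mathcal I$;
\item if $k^2\in\mathcal I$ and $\sin kL_c=0$, then $\cos k\ell_j\neq0$ for all $j$, and $\sin 2kL_{c'}\ne0$ for all $c'\neq c$.
\end{itemize}
The regular lengths form an open set, and the third condition holds almost everywhere.

\begin{thm}\label{thm:comb}
Let $d\ge2$ and $\delta>0$, and let $\mathcal P$ be a compact set of regular lengths. There is $\kappa>0$ such that, for every sufficiently large $\lambda$, all $(\ell,L)\in\mathcal P$ outside a set of measure at most $\lambda^{-\kappa}$, and all $\omega\in\Omega^d$,
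\[
\sigma(H(\Gamma_\omega))\cap\mathcal I=\Sigma\sqcup F.
\]
Here $\Sigma$ is a Cantor set of zero Lebesgue measure that satisfies \eqref{eq:dim}, and the spectrum is purely singular continuous on $\Sigma$. The points of $F$ are eigenvalues of infinite multiplicity.
\end{thm}

We use one result from the spectral theory of the Fibonacci chain, and only to exclude eigenvalues.

\begin{thm}[{\cite[App.~A]{DG11}; see also \cite{Yes13}}]\label{thm:DG}
A Jacobi matrix with zero diagonal, whose off-diagonal entries take two distinct positive values arranged according to an element of $\Omega$, has no eigenvalues.
\end{thm}

\section{Local operators and decimation}\label{sec:alg}

In this section we set up the algebra in which the iteration takes place. It is a weighted version of the algebra of doubly pointed patterns of \cite{Kel95}. Throughout, $\eps>0$ is a small number, which is chosen after all other constants. Constants $C$ may depend on $d$ and on fixed compact sets of parameters. They never depend on $\eps$, on the tiling, or on the number of decimations performed. An operator is \emph{symmetric} if it equals its transpose, with no complex conjugation.

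\subsection{The algebra}
We now let a sequence $\eta$ label the bonds of $\Z$, with $\eta_x$ the label of $\{x,x+1\}$. We write $\lw=\la$ (weak) and $\ls=\lb$ (strong). Let $\Omega_2$ be the full shift and $\Omega_1$ the set of sequences without $\ls\ls$, so that $\Omega\subset\Omega_1\subset\Omega_2$.

\begin{defn}
Take a nearest-neighbor walk on $\Z$ from $0$ to $y$. Prescribe labels on all bonds that it crosses, and possibly on other bonds with an endpoint on the walk. The associated \emph{monomial} is the family of operators, indexed by $\eta$, that sends $\delta_x$ to $\delta_{x+y}$ if $\eta_{x+\cdot}$ has the prescribed labels, and to $0$ otherwise. Its \emph{degree} is the number of steps that cross a weak bond.
\end{defn}

Put
\[
\chi(k)=\int_0^k\min(1,6/u)\,du.
\]
For $\Omega'\in\{\Omega,\Omega_1,\Omega_2\}$, let $\B(\Omega')$ consist of the families $Y=(Y_\eta)_{\eta\in\Omega'}$ for which
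\[
\|Y\|=\inf\Big\{\sum_i|y_i|\,\eps^{-\chi(\deg N_i)}:\ Y=\sum_iy_iN_i,\ N_i\text{ monomials}\Big\}<\infty.
\]
Monomials multiply by concatenation of walks, and $\chi$ is subadditive. Hence $\B(\Omega')$ is a unital Banach algebra. Transposition is isometric, and restriction to a smaller shift is contractive. The norm dominates the operator norms on $\ell^2$ and on $\ell^\infty$.

Let $D_\ls$ and $D_\lw$ be the monomials that move one step to the right across a strong bond and a weak bond, respectively. Set
\[
S=D_\ls+D_\ls^\top,\qquad W=D_\lw+D_\lw^\top,\qquad\text{so that}\quad\|S\|\le2,\quad\|W\|\le2/\eps.
\]
Fix $\eta^0\in\Omega$ with $\eta^0_{-1}=\lw$ and $\eta^0_0=\ls$. Let $\alpha(Y)$, $\beta(Y)$ and $\gamma(Y)$ be the entries of $Y_{\eta^0}$ at $(0,0)$, $(0,1)$ and $(-1,0)$, and put
\[
Y^\circ=Y-\alpha(Y)-\beta(Y)S-\gamma(Y)W.
\]
Then $1^\circ=S^\circ=W^\circ=0$ and
\begin{equation}\label{eq:functionals}
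|\alpha(Y)|,|\beta(Y)|\le\|Y\|,\qquad|\gamma(Y)|\le\eps\|Y\|,\qquad\|Y^\circ\|\le6\|Y\|.
\end{equation}

\subsection{Decimation}
Fix $m\in\{1,2\}$. Given $\eta\in\Omega_2$, subdivide each strong bond into $m$ steps and each weak bond into $m+1$ steps. Call the original sites \emph{marked}. A \emph{site walk} is a nearest-neighbor walk together with a prescription of which of the visited sites are marked, its two ends being marked. Like a monomial, it defines an operator on $\ell^2$ of the marked sites: one follows the walk from each site at which the prescription is met.

\begin{lem}\label{lem:walk}
The operator of a site walk of length $k$ is zero or a monomial. If it is a monomial, of degree $l$ say, then one of the following holds.
\begin{enumerate}
\item It is the identity.
\item The walk goes straight to an adjacent marked site. The operator is then one of $D_\ls,D_\ls^\top,D_\lw,D_\lw^\top$, and $\chi(k)=k=l+m$.
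\item $\chi(k)\ge\chi(l)+m+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Record the successive marked sites visited. This gives a walk that crosses strong bonds $l'$ times and weak bonds $l$ times, where $k\ge ml'+(m+1)l$. Suppose the site walk goes $o$ steps beyond an extreme marked site. This imposes no condition if $o<m$, forces the adjacent bond to be weak if $o=m$, and is impossible if $o>m$. So a nonzero operator is a monomial of degree $l$.

If $l+l'=0$ and (1) fails, then $k\ge2m$. If $l+l'=1$ and (2) fails, then $k>l+m$. If $l+l'\ge2$, then $k\ge l+2m$. In all three cases $k\ge\max(l+m+1,2l)$. For $l\le3$ this gives (3), since $\chi$ is the identity on $[0,6]$. For $l\ge3$ we have $\chi(2l)-\chi(l)=\int_1^2\min(l,6/u)\,du\ge3$.
\end{proof}

For a sequence in $\Omega_1$, the strong bonds divide $\Z$ into \emph{clusters}, which are single sites (atoms) or pairs (molecules). The operator $S$ has the eigenvalue $0$ on an atom and the eigenvalues $\pm1$ on a molecule. For $\nu\in\{-1,0,1\}$ let $m_\nu=2-|\nu|$, and define the substitutions
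\[
\sigma_{\pm1}:\ \ls\mapsto\ls\lw,\ \ \lw\mapsto\ls\lw\lw,\qquad\qquad
\sigma_0:\ \ls\mapsto\lw\ls\lw,\ \ \lw\mapsto\lw\ls\lw\ls\lw.
\]
They map $\Omega_2$ into $\Omega_1$. In $\sigma_\nu\eta$, mark the clusters on which $S$ has the eigenvalue $\nu$. The chain of clusters is then exactly the subdivision of $\eta$ with $m=m_\nu$. Two applications of (F) show that $\sigma_\nu$ maps $\Omega$ onto $\Omega$, up to shifts.

Let $V_\nu$ send $\delta_x$ to the $\nu$-eigenvector of $S$ on the $x$th marked cluster, that is, to $\delta_y$ or to $(\delta_y+\nu\delta_{y+1})/\sqrt2$. It is an isometry, and $\Pi_\nu=V_\nu V_\nu^\top$ is a polynomial in $S$. Define
\[
(\mathcal C_\nu Y)_\eta=V_\nu^\top Y_{\sigma_\nu\eta}V_\nu.
\]

\begin{lem}\label{lem:dec}
The map $\mathcal C_\nu$ sends $\B(\Omega_1)$ to $\B(\Omega_2)$, and $\B(\Omega)$ to $\B(\Omega)$. With $Y'=\mathcal C_\nu Y$ and $m=m_\nu$,
\begin{equation}\label{eq:dec}
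\|Y'\|\le C\|Y\|,\qquad\|Y'-\alpha(Y')\|\le C\eps^m\|Y\|.
\end{equation}
If $Y$ is symmetric, then
\begin{equation}\label{eq:dec2}
\|(Y')^\circ\|\le C\eps^{m+1}\|Y\|.
\end{equation}
Conversely, $\|V_\nu YV_\nu^\top\|\le\eps^{-24}\|Y\|$ for $Y\in\B(\Omega)$.
\end{lem}

\begin{proof}
A monomial of degree $k$ is a sum of at most four monomials with the same walk in which every bond touching the walk is labeled. Such a labeling amounts to prescribing the types of the visited clusters and the position of the starting site in its cluster. So $\mathcal C_\nu$ maps each of them to zero, or to the operator of a site walk of length $k$ times a number of modulus at most one. By Lemma \ref{lem:walk}, $Y'=y_0+Y_1+Y_2$, where $y_0$ is a scalar, $Y_1$ is a combination of $D_\ls,D_\lw$ and their transposes, and
\[
|y_0|\le C\|Y\|,\qquad\|Y_1\|\le C\eps^m\|Y\|,\qquad\|Y_2\|\le C\eps^{m+1}\|Y\|.
\]
This gives \eqref{eq:dec}. If $Y$ is symmetric, we symmetrize the decomposition. Then $Y_1^\circ=0$, which gives \eqref{eq:dec2}.

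For the last claim, let $N$ be a monomial of degree $k$ that is nonzero on $\Omega$. It prescribes at most $2k+3$ consecutive labels, since $\ls\ls$ does not occur. An occurrence of these labels in $\eta$ is equivalent to an occurrence in $\sigma_\nu\eta$ of their image, extended by at most one bond on each side so that the end clusters are marked. This word has at most $10k+17$ letters. Hence $V_\nu NV_\nu^\top$ is a combination, with coefficients of modulus at most one, of at most four monomials of degree at most $34(k+1)$. Finally, $\chi(34(k+1))\le\chi(k)+23$.
\end{proof}

\subsection{Several variables}
Define the algebra $\B_d$ of families indexed by $\Omega^d$ in the same way, using the products $N_1\otimes\dots\otimes N_d$ of monomials with the weights $\prod_j\eps^{-\chi(\deg N_j)}$. For $Y\in\B(\Omega)$ we write $Y^{(j)}$ for $Y$ acting in the $j$th variable.

Let $\E_j$ replace the factor $N_j$ by the scalar $\alpha(N_j)$. This is well defined on $\B_d$, since it amounts to taking a matrix entry in the $j$th variable at $\eta^0$. The $\E_j$ are commuting contractive projections. So each $X\in\B_d$ decomposes as
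\[
X=\sum_{J\subset\{1,\dots,d\}}X_J,\qquad X_J=\prod_{j\in J}(1-\E_j)\prod_{j\notin J}\E_j\,X.
\]
The component $X_J$ acts trivially in the variables outside $J$. In particular $X_\varnothing$ is a scalar, and $X_{\{j\}}$ may be regarded as an element of $\B(\Omega)$. The components with $|J|\geq2$ are the obstruction to separation of variables. Applied term by term, Lemma \ref{lem:dec} holds in each variable of $\B_d$, with $\E_j$ in place of $\alpha$ in \eqref{eq:dec}. We shall need \eqref{eq:dec2} only for one-variable operators.

\section{Renormalization of the Fibonacci chain}\label{sec:1d}

Our aim here is to decimate the chain $S+\rho W$ arbitrarily many times, with uniform bounds.

For symmetric idempotents $P,\Pi$ that are close in one of our algebras, set
\begin{equation}\label{eq:kato}
Q(P,\Pi)=P\,\Pi\,\big(1-(P-\Pi)^2\big)^{-1/2}.
\end{equation}
The element $(P-\Pi)^2$ commutes with $P$ and $\Pi$, and one finds $Q^\top Q=\Pi$ and $QQ^\top=P$; see \cite[I.4.6]{Kat}.

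Let $h\in\B(\Omega_1)$ be symmetric and close to $S$. Let $P_\nu(h)$ be its Riesz projection for the circle $|z-\nu|=1/2$, and put
\[
Q_\nu=Q(P_\nu(h),\Pi_\nu),\qquad U_\nu(h)=Q_\nu V_\nu,\qquad
\mathcal R_\nu(h)=\mathcal C_\nu(Q_\nu^\top hQ_\nu)\in\B(\Omega_2).
\]
There is an absolute constant $c_0>0$ such that $Q_\nu$ is holomorphic in $h$, and bounded independently of $\eps$, for $\|h-S\|<2c_0$. We have
\begin{equation}\label{eq:inter}
U_\nu^\top U_\nu=1,\qquad U_\nu U_\nu^\top=P_\nu(h),\qquad hU_\nu=U_\nu\mathcal R_\nu(h).
\end{equation}
We fix $r_0=c_0/10$.

\begin{prop}\label{prop:1d}
Let $0<r_1<r_0$, let $\eps$ be small, and let $\rho=\eps r$ with $r\in\C$, $r_1<|r|<2r_0$. For the finite words $I$ over $\{-1,0,1\}$ there are symmetric elements $h_I(\rho)\in\B(\Omega_2)$ and signs $\varsigma_I$ such that $h_\varnothing=S+\rho W$ and
\begin{gather}
\mathcal R_\nu(h_I)=\alpha_{I\nu}+\beta_{I\nu}h_{I\nu},\qquad|\alpha_{I\nu}-\nu|\le C\eps,\qquad C^{-1}\le\eps^{-m_\nu}|\beta_{I\nu}|\le C,\label{eq:rg}\\
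h_I=S+\varsigma_I\rho W+R_I(\rho),\qquad\|R_I(\rho)\|\le C\eps.\label{eq:form}
\end{gather}
The elements $h_I$ and the scalars $\alpha_{I\nu},\beta_{I\nu}$ are holomorphic in $r$ and real for real $r$.
\end{prop}

Composing the relations \eqref{eq:inter} along $I=\nu_1\dots\nu_n$ gives
\begin{equation}\label{eq:total}
h_\varnothing U_I=U_I(e_I+\tau_Ih_I),\qquad U_I^\top U_I=1,
\end{equation}
where $e_\varnothing=0$, $\tau_\varnothing=1$, $e_{I\nu}=e_I+\tau_I\alpha_{I\nu}$ and $\tau_{I\nu}=\tau_I\beta_{I\nu}$. Here $h_I$ is taken at any $\eta\in\Omega_2$ and $h_\varnothing$ at $\sigma_I\eta$, with $\sigma_I=\sigma_{\nu_1}\circ\dots\circ\sigma_{\nu_n}$.

\begin{proof}
\textbf{\textit{Step 1: Leading order.}}
Let $h=S+\rho W$ and $m=m_\nu$. With $M_i=V_\nu^\top(h-\nu)^iP_\nu(h)V_\nu$ we have $\mathcal R_\nu(h)=\nu+M_0^{-1/2}M_1M_0^{-1/2}$. In operator norm these are power series in $\rho$ on a fixed disc, with $M_0=1+O(\rho)$ and $M_1=O(\rho)$.

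Consider adjacent marked clusters separated by $k$ weak bonds. All entries of $M_1$ and $M_0^{-1/2}$ across this gap are $O(\rho^k)$. Up to $O(\rho^{k+1})$, the entry of $\mathcal R_\nu(h)$ between the two clusters therefore equals that of $M_1$, and comes from the straight path in the resolvent expansion. It is the product of $\rho^k$, the two end amplitudes of the eigenvectors, and the entry of $(\nu-S)^{-1}$ across each intermediate cluster. This gives
\begin{equation}\label{eq:lead}
\beta(\mathcal R_\nu h)=b_\nu\rho^m+O(\rho^{m+1}),\qquad
\gamma(\mathcal R_\nu h)=\varsigma_\nu b_\nu\rho^{m+1}+O(\rho^{m+2}),
\end{equation}
with $b_{\pm1}=\pm\frac12$, $\varsigma_{\pm1}=\pm1$ and $b_0=\varsigma_0=-1$. Let $\varsigma_I$ be the product of the $\varsigma_\nu$ along $I$.

\textbf{\textit{Step 2: One decimation.}}
Assume inductively that
\begin{equation}\label{eq:ind1}
h_I=S+\rho_IW+h_I^\circ,\qquad|\rho_I-\varsigma_I\rho|\le|\rho|/4,\qquad\|h_I^\circ\|\le C_1\eps.
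\end{equation}
Then $\|h_I-S\|\le c_0$. Removing $h_I^\circ$ changes $Q_\nu^\top h_IQ_\nu$ by $O(C_1\eps)$. By \eqref{eq:dec} and \eqref{eq:functionals}, formulas \eqref{eq:lead} therefore hold for $h_I$, with $\rho_I$ in place of $\rho$.

Define $\alpha_{I\nu}=\alpha(\mathcal R_\nu h_I)$ and $\beta_{I\nu}=\beta(\mathcal R_\nu h_I)$, and define $h_{I\nu}$ by \eqref{eq:rg}. The bound on $\beta_{I\nu}$ follows from \eqref{eq:lead}, and the bound on $\alpha_{I\nu}$ from $\|h_I-S\|_\op\le C\eps$. For small $\eps$ we have $|\beta_{I\nu}|\ge|\rho|^m/8$. So \eqref{eq:dec2} gives $\|h_{I\nu}^\circ\|\le C\eps$ with $C$ independent of $C_1$, and we take this constant as $C_1$. Finally,
\begin{equation}\label{eq:drift}
\rho_{I\nu}=\varsigma_\nu\rho_I(1+O(\eps)).
\end{equation}
It remains to show that the errors in \eqref{eq:drift} do not accumulate.

\textbf{\textit{Step 3: Traces.}}
For $h_\varnothing$ at energy $E$, a bond of weight $w\in\{1,\rho\}$ has the transfer matrix $\left(\begin{smallmatrix}E/w&-1/w\\w&0\end{smallmatrix}\right)$. Let $x_I(\xi)$, $y_I(\xi)$ and $z_I(\xi)$ be the traces of the transfer matrices of $\sigma_I(\ls)$, $\sigma_I(\lw)$ and $\sigma_I(\ls\lw)$ at $E=e_I+\tau_I\xi$. Thus
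\[
x_\varnothing=\xi,\qquad y_\varnothing=\xi/\rho,\qquad z_\varnothing=\xi^2/\rho-\rho-1/\rho.
\]
By the Cayley--Hamilton theorem, at a fixed energy the triple for $I\nu$ is obtained from the triple for $I$ by $m+1$ applications of $(x,y,z)\mapsto(y,z,yz-x)$. This map preserves $x^2+y^2+z^2-xyz$, so
\begin{equation}\label{eq:fricke}
x_I^2+y_I^2+z_I^2-x_Iy_Iz_I=(\rho+1/\rho)^2.
\end{equation}
We add to the induction the hypothesis
\begin{equation}\label{eq:ind2}
|x_I|\le3,\qquad|y_I|\le3/|\rho|\qquad\text{on }|\xi|\le2.
\end{equation}
By \eqref{eq:fricke}, it implies $|z_I|\le C/\eps$ on the same disc. The traces of $\sigma_{I\nu}(\ls)$ and $\sigma_{I\nu}(\lw)$ are then $O(\eps^{-m})$ and $O(\eps^{-m-1})$ there. We substitute $\alpha_{I\nu}+\beta_{I\nu}\xi$ for $\xi$ and apply Cauchy's estimate, which gives
\begin{equation}\label{eq:second}
|x_{I\nu}''|\le C\eps,\qquad|y_{I\nu}''|\le C\qquad\text{on }|\xi|\le3.
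\end{equation}

\textbf{\textit{Step 4: The ratio does not drift.}}
The relations \eqref{eq:total} hold on $\ell^\infty$. Suppose that $h_{I\nu}$, taken at a periodic sequence, has a Bloch eigenvector with eigenvalue $\xi$ and multiplier $e^{i\theta}$. Then $U_{I\nu}$ maps it to a nonzero Bloch solution for $h_\varnothing$ with the same multiplier. Hence the corresponding trace equals $2\cos\theta$ at $\xi$. We use this three times.

On the constant sequence $\ls$, the multipliers $\pm1$ give eigenvalues $\pm2+O(\eps)$, at which $x_{I\nu}=\pm2$. By \eqref{eq:second},
\[
x_{I\nu}(\xi)=\xi+O(\eps),\qquad|\xi|\le3.
\]
On the constant sequence $\lw$, every monomial that moves a site has positive degree. So the multipliers $\pm1$ give eigenvalues $\xi_0\pm2\rho_{I\nu}+O(\eps^2)$, where $\xi_0=O(\eps)$, and at these points $y_{I\nu}=\pm2$. By \eqref{eq:second},
\[
y_{I\nu}(\xi)=\xi/\rho_{I\nu}+O(1),\qquad|\xi|\le3.
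\]
On the sequence with period $\ls\lw$, the Bloch matrix for the multiplier $i$ is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+O(\eps)$. So $z_{I\nu}$ vanishes at a point $1+O(\eps)$.

At that point \eqref{eq:fricke} gives $\rho_{I\nu}=\pm\rho(1+O(\eps))$, with a constant independent of $I$. By \eqref{eq:ind1} and \eqref{eq:drift}, the sign is $\varsigma_{I\nu}$. This proves \eqref{eq:ind1}, \eqref{eq:ind2} and \eqref{eq:form} for $I\nu$.
\end{proof}

From now on all sequences belong to $\Omega$. For real $\rho$, let $\Sigma_I\subset[-2,2]$ be the spectrum of $h_I$. By \eqref{eq:inter} and \eqref{eq:rg}, it is the union of the three sets
\begin{equation}\label{eq:pieces}
\Sigma_I^\nu=\alpha_{I\nu}+\beta_{I\nu}\Sigma_{I\nu}\subset[\nu-\tfrac14,\nu+\tfrac14].
\end{equation}

\section{Asymptotic separation of variables}\label{sec:kam}

This section proves an abstract form of the main theorems. Fix $m_1,\dots,m_d\in\{1,2\}$ and a compact cube
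\[
\mathcal Q\subset\{(a,r)\in\R^d\times\R^d:\ a_j\ne0,\ 0<|r_j|<r_0\text{ for all }j\}.
\]
From here on, $m_j$ with a direction as its index refers to these numbers.

\begin{thm}\label{thm:kam}
There is $\kappa_0(d)>0$ such that the following holds for $0<\kappa\le\kappa_0$ and small $\eps$. Let
\[
K(q)=E(q)+\sum_j\eps^{m_j}a_j(S+\eps r_jW)^{(j)}+X(q)\in\B_d
\]
be symmetric, holomorphic in $q=(a,r)$ on a fixed complex neighborhood of $\mathcal Q$, and real for real $q$. Suppose that $E$ is a scalar, $X_\varnothing=0$, and
\begin{equation}\label{eq:start}
\|X_{\{j\}}\|\le C\eps^{m_j+1},\qquad\|X_J\|\le C\prod_{j\in J}\eps^{m_j}\quad(|J|\ge2).
\end{equation}
Then, for $q\in\mathcal Q$ outside a set of measure $C\eps^\kappa$ and for every $\eta\in\Omega^d$, the operator $K(q)_\eta$ has no eigenvalues, and its spectrum $\Sigma$ is a Cantor set with
\begin{equation}\label{eq:dim2}
\frac{d\log(1+\sqrt2)}{(1+\kappa d)\log(1/\eps)}\le\dim_H\Sigma\le\overline{\dim}_B\Sigma\le\frac{d\log(1+\sqrt2)}{\log(1/\eps)-C}.
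\end{equation}
Moreover, $\|[\hat x,e^{-iTK}]\|_\op\le C(1+|T|)^{C/\log(1/\eps)}$ for every $3$-Lipschitz function $\hat x:\Z^d\to\R$.
\end{thm}

\subsection{The tree of decimations}
We decimate one variable at a time. A \emph{node} of depth $n$ is a word $v\in\{-1,0,1\}^n$. It carries words $I_1,\dots,I_d$ and integers $N_1,\dots,N_d$. At the root, $I_i$ is empty and $N_i=m_i$. The \emph{active direction} $j$ at $v$ is the first index for which $N_j$ is minimal. To pass to the child $v\nu$, we append $\nu$ to $I_j$ and add $2-|\nu|$ to $N_j$. Put
\[
s_i=\eps^{N_i},\qquad s=\max_is_i,\qquad\Lambda=\eps^{-\kappa(n+1)}.
\]
The $N_i$ differ by at most $2$, and $n+d\le\sum_iN_i\le3d\min_iN_i$. Thus
\begin{equation}\label{eq:scales}
\eps^2s\le s_i\le s,\qquad s\le\eps^{(n+1)/(3d)}.
\end{equation}
For any fixed $C$ we may assume that $C^{n+1}\le\Lambda$ for all $n$.

Let $\mathcal D$ be a slightly larger cube than $\mathcal Q$, with the same properties. For $p=(a,r)$ in a fixed complex neighborhood of $\mathcal D$, the separable reference operator at $v$ is
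\[
L_v(p)=\sum_iu_i\,h_{I_i}(\eps r_i)^{(i)},\qquad u_i=\eps^{m_i}a_i\tau_{I_i}(\eps r_i).
\]
By \eqref{eq:rg}, $C^{-n-1}s_i\le|u_i|\le C^{n+1}s_i$.

We measure operators at $v$ in two ways. Let $\pi_J=\prod_{i\in J}(s_i/s)$. Let $\mu_{\{i\}}=s_i^{9/8}$, and $\mu_J=\eps^{1/4}s^{9/8}\pi_J$ for $|J|\ge2$. Define
\[
|X|=\sum_J\frac{\|X_J\|}{\pi_J},\qquad[X]_v=\max_{J\ne\varnothing}\frac{\|X_J\|}{\mu_J}.
\]
The product $X_JY_{J'}$ acts trivially outside $J\cup J'$, so $|XY|\le C|X||Y|$. Also $|L_v(p)|\le C^{n+1}s$. By \eqref{eq:scales}, $\eps^{1/4}s^{9/8}\pi_J\le\mu_J\le s^{9/8}\pi_J$ for every nonempty $J$. Hence
\begin{equation}\label{eq:compare}
|X-X_\varnothing|\le2^ds^{9/8}[X]_v,\qquad[X]_v\le\eps^{-1/4}s^{-9/8}|X|.
\end{equation}
We shall show that the error $[X]_v$ grows by at most a constant factor at each step. Because of the exponent $9/8$, the error then decays geometrically relative to $L_v$.

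\subsection{Resonances and the resolvent}
For real $p$, the spectrum of $L_v(p)$ is the union of the three sets
\[
\Xi_\nu=u_j\Sigma_{I_j}^\nu+\sum_{i\ne j}u_i\Sigma_{I_i},\qquad\nu=-1,0,1,
\]
where $j$ is the active direction. We call $p$ \emph{resonant} at $v$ if two of these sets are at distance at most $s/\Lambda$. For nonresonant $p$ the three sets may still interlace.

\begin{lem}\label{lem:res}
For $\kappa\le1/2$, the set of $p\in\mathcal D$ that are resonant at $v$ has measure at most $C^{n+1}/\Lambda$.
\end{lem}

\begin{proof}
Fix all coordinates except $a_j$. At a resonance there are points $\xi_i,\xi_i'\in\Sigma_{I_i}$, with $\xi_j$ and $\xi_j'$ in different pieces \eqref{eq:pieces}, such that $|\sum_iu_i(\xi_i-\xi_i')|\le s/\Lambda$. Iterating \eqref{eq:pieces} divides each $\Sigma_{I_i}$ into $3^{n+1}$ sets of diameter at most $4(C\eps)^{n+1}\le4/\Lambda$. Choose one point in each of these sets. Replacing $\xi_i,\xi_i'$ by the chosen points changes the sum by at most $C^{n+1}s/\Lambda$.

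There are at most $9^{d(n+1)}$ combinations of chosen points. For each of them the sum is affine in $a_j$, with slope of modulus at least $C^{-n-1}s$, because $|\xi_j-\xi_j'|\ge1/2$. So each combination excludes an interval of length at most $C^{n+1}/\Lambda$.
\end{proof}

The next lemma is the reason for the logarithmic growth of $\chi$.

\begin{lem}\label{lem:green}
There is $b$, depending only on $d$, such that for $p\in\mathcal D$ and $\dist(z,\sigma(L_v(p)))\ge s/(4\Lambda)$ the resolvent $G=(z-L_v(p))^{-1}$ belongs to $\B_d$ and $|G|\le\Lambda^b/s$.
\end{lem}

\begin{proof}
Put $D=s/(4\Lambda)$, so that $|u_i|\le\Lambda^2D$. We first show that $\|G\|\le\Lambda^{b_1}/s$ with $b_1=b_1(d)$.

\textbf{\textit{Case 1: $\Lambda^2\le\eps^{-1/2}$.}}
Let $L^0=\sum_iu_iS^{(i)}$. By \eqref{eq:form}, $\|L_v-L^0\|_\op\le C\eps\Lambda^2D\le D/2$. The resolvent of $L^0$ is a combination of the $3^d$ tensor products of the $\Pi_\nu$, so $\|(z-L^0)^{-1}\|\le C/D$. Expand $G$ in powers of
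\[
L_v-L^0=\sum_iu_i(\varsigma_{I_i}\eps r_iW+R_{I_i})^{(i)}.
\]
In a product with $k_i$ factors $W^{(i)}$, add the degrees of these factors before using the subadditivity of $\chi$. Together they contribute a weight of at most $\eps^{-\sum_i\chi(k_i)}$. The term of order $k$ thus has norm at most
\[
CD^{-1}(C\eps\Lambda^2)^k\eps^{-\min(k,\,d\chi(k))}.
\]
Choose $k_1(d)$ such that $d\chi(k)\le k/4$ for $k>k_1$. The terms with $k\le k_1$ are at most $CD^{-1}(C\Lambda^2)^{k_1}$. The others are at most $CD^{-1}(C\eps^{1/4})^k$. Summing gives the claim.

\textbf{\textit{Case 2: $\Lambda^2>\eps^{-1/2}$.}}
Let $k$ be minimal with $\eps^{k/2}\Lambda^2\le\eps$. Then $\eps^{-k}\le\Lambda^4\eps^{-3}\le\Lambda^{16}$. Decimate every variable $k$ more times, using Proposition \ref{prop:1d}. This splits $L_v$ into $3^{dk}$ blocks $e+L'$, where $e$ is a scalar and $\|L'\|\le C\eps^{k/2}\Lambda^2D\le C\eps D$. The spectrum of a block lies in that of $L_v$, so $|z-e|\ge D/2$. A Neumann series gives $\|(z-e-L')^{-1}\|\le4/D$.

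We recover $G$ by undoing the $dk$ decimations and summing over the blocks. By Lemma \ref{lem:dec}, each map $Y\mapsto U_\nu YU_\nu^\top$ has norm at most $C\eps^{-24}$. So $\|G\|\le4\eps^{-25dk}/D\le4\Lambda^{400d}/D$.

\textbf{\textit{The components of $G$.}}
Let $g=\Lambda^{b_1}/s$, fix $J$, and let $c>0$ be a small constant. For each $i\in J$ with $|u_i|\le c/g$, regard $u_i$ as a free complex variable in the disc of radius $c/g$. By a Neumann series, $G$ is holomorphic on this polydisc and $\|G\|\le2g$. If one of these variables $u_i$ vanishes, then $G$ acts trivially in direction $i$, and so $G_J=0$. The Schwarz lemma gives
\[
\|G_J\|\le Cg\prod_{i\in J}\min(1,g|u_i|/c)\le Cg\Lambda^{d(b_1+1)}\pi_J.\qedhere
\]
\end{proof}

We now fix $B=2b+3$ and $\kappa_0=1/(360dB)$. For $\kappa\le\kappa_0$, \eqref{eq:scales} gives
\begin{equation}\label{eq:small}
\Lambda^{3B}\le s^{-1/40}.
\end{equation}

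\subsection{One step of the iteration}

\begin{lem}\label{lem:step}
There is a constant $A$ with the following property. Let $p_*\in\mathcal D$ be nonresonant at a node $v$ of depth $n$. Let $K=E+L_v(p)+X$, where $p$ is complex, $X$ is symmetric, and
\[
|p-p_*|\le\Lambda^{-B},\qquad X_\varnothing=0,\qquad[X]_v\le A^n\eps^{1/2}.
\]
For $\nu\in\{-1,0,1\}$, let $U=U_\nu(h_{I_j}(\eps r_j))$ act in the active direction. Then there is $\widetilde U_\nu=QU$, with $Q\in\B_d$ and $\|Q\|\le C$, such that
\[
K_\nu:=\widetilde U_\nu^\top K\widetilde U_\nu=E'+L_{v\nu}(p')+X',
\]
where $X'$ is symmetric, $X'_\varnothing=0$ and
\begin{equation}\label{eq:step}
[X']_{v\nu}\le A[X]_v,\qquad|p'-p|\le s^{1/10},\qquad\|\widetilde U_\nu-U\|_\op\le s^{1/10}.
\end{equation}
The new data are holomorphic in the old data.

If the data are real and $p$ is itself nonresonant, then the new data are real and do not depend on $p_*$. In this case the $\widetilde U_\nu$ give a unitary equivalence $K\cong K_{-1}\oplus K_0\oplus K_1$, and the three spectra are at least $s/(2\Lambda)$ apart.
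\end{lem}

\begin{proof}
\textbf{\textit{Step 1: Block diagonalization.}}
Let $\mathcal K_\nu$ be the boundary of
\[
\{z:\ \dist(\operatorname{Re}z,\Xi_\nu(p_*))\le s/(4\Lambda),\ |\operatorname{Im}z|\le s/(4\Lambda)\}.
\]
This contour consists of finitely many rectangles of total length at most $\Lambda s$. Lemma \ref{lem:green} applies to $L_v(p_*)$ on it. Write $L=L_v(p)$. Cauchy's estimate gives $|L-L_v(p_*)|\le\Lambda^{1-B}s$.

Put $\theta=\Lambda^B|X|/s$. By \eqref{eq:compare} and \eqref{eq:small}, $C\theta\le s^{1/10}$. For $|\zeta|\le1/\theta$ and $z\in\mathcal K_\nu$, a Neumann series gives $|(z-L-\zeta X)^{-1}|\le C\Lambda^b/s$. Let $P(\zeta)$ be the Riesz projection of $L+\zeta X$ for $\mathcal K_\nu$. By the resolvent identity, $|P(\zeta)-P(0)|\le C\Lambda^{-2}$.

The projection $P=P(0)$ equals $UU^\top$. This holds at $p_*$ by the definition of $\Xi_\nu$, for real $p$ by continuity of the sets $\Xi_\nu$, and for complex $p$ by analytic continuation. Since $s_j=s$, we have $|P|\le C$. Using \eqref{eq:kato}, set
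\[
Q(\zeta)=Q(P(\zeta),P),\qquad Y(\zeta)=Q(\zeta)^\top(L+\zeta X)Q(\zeta),\qquad\widetilde U_\nu=Q(1)U.
\]
On $|\zeta|\le1/\theta$ we have $|Q(\zeta)|\le C$ and $|Y(\zeta)|\le\Lambda s$. Cauchy's estimate gives $|Q(1)-P|\le C\theta$, which proves the last bound in \eqref{eq:step}.

We have $Q'(0)=P'(0)P$ and $PP'(0)P=0$, and $L$ commutes with $P$. Hence $Y(0)=PLP$ and $Y'(0)=PXP$. Put $\widetilde X=X+Y(1)-Y(0)-Y'(0)$. Then $|\widetilde X-X|\le2\Lambda s\theta^2$, and by \eqref{eq:compare} and \eqref{eq:small},
\begin{equation}\label{eq:quad}
[\widetilde X-X]_v\le C\Lambda^{2B+1}\eps^{-1/4}s^{1/8}[X]_v^2\le[X]_v.
\end{equation}
So the small denominators affect only a quadratic term. With $\Phi(\cdot)=U^\top(\cdot)\,U$, we obtain
\[
K_\nu=E+u_j\alpha_{I_j\nu}+L_{v\nu}(p)+\Phi\widetilde X.
\]

Suppose that the data are real and $p$ is nonresonant. The norm $\|X\|_\op$ is smaller than the distance from $\sigma(L)$ to the contours, and smaller than $s/(4\Lambda)$. So $P(1)$ is the spectral projection of $L+X$ for the $s/(4\Lambda)$-neighborhood of $\Xi_\nu(p)$, and $\widetilde U_\nu$ is a real isometry onto its range. This proves the last paragraph of the lemma, since the remaining steps are explicit real formulas.

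\textbf{\textit{Step 2: The components with $J\ne\{j\}$.}}
Write $m=2-|\nu|$, and let $\mu'_J$ be the weights at $v\nu$. The map $\Phi$ commutes with $\E_i$ for $i\ne j$, and it fixes the operators that act trivially in direction $j$. By \eqref{eq:dec},
\[
\|(\Phi\widetilde X)_J\|\le
\begin{cases}
C\eps^m\|\widetilde X_J\|,&j\in J,\\
\|\widetilde X_J\|+C\|\widetilde X_{J\cup\{j\}}\|,&j\notin J.
\end{cases}
\]
In passing to $v\nu$, the number $s_j$ is multiplied by $\eps^m$, the other $s_i$ are unchanged, and $s$ does not increase. For $|J|\ge2$ we have $\mu_J=\eps^{1/4}s^{9/8-|J|}\prod_{i\in J}s_i$, where the power of $s$ is negative. It follows that
\[
\mu_J'\ge\eps^m\mu_J\quad(j\in J,\ |J|\ge2),\qquad
\mu_J'\ge\mu_J\ge\mu_{J\cup\{j\}}\quad(j\notin J,\ J\ne\varnothing).
\]
Together with \eqref{eq:quad}, this gives $\|(\Phi\widetilde X)_J\|\le C\mu_J'[X]_v$ for all nonempty $J\neq\{j\}$.

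\textbf{\textit{Step 3: Adjusting the parameters.}}
By \eqref{eq:dec} and \eqref{eq:dec2}, the remaining component is $(\Phi\widetilde X)_{\{j\}}=\beta S+\gamma W+X^\circ$, where
\[
|\beta|+|\gamma|/\eps\le\varkappa,\qquad\|X^\circ\|\le\eps\varkappa,\qquad\varkappa:=C\eps^ms^{9/8}[X]_v.
\]
Let $uh(\rho)=u(S+\varsigma\rho W+R(\rho))$ be the $j$th summand of $L_{v\nu}(p)$, where $\rho=\eps r_j$. Define $u'$ and $\rho'=\eps r_j'$ by
\[
u'=u+\beta,\qquad u'\rho'=u\rho+\varsigma\gamma.
\]
Define $a_j'$ by $u'=\eps^{m_j}a_j'\tau_{I_j\nu}(\rho')$, and leave the other coordinates of $p$ unchanged. Since $|u|\ge C^{-n-1}\eps^ms$, the ratio $\varkappa/|u|$ is small, and $|r_j'-r_j|\le C\varkappa/|u|$. Cauchy's estimate for $\tau_{I_j\nu}$ then gives $|p'-p|\le\Lambda s^{1/8}\le s^{1/10}$. Moreover,
\[
uh(\rho)+\beta S+\gamma W=u'h(\rho')+\big(uR(\rho)-u'R(\rho')\big).
\]
By \eqref{eq:form} and Cauchy's estimate, both $R$ and its derivative in $r_j$ have norm at most $C\eps$. So the last bracket has norm at most $C\eps\varkappa$.

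After moving scalars into $E'$, we are left with
\[
\|X'_{\{j\}}\|\le C\eps^{m+1}s^{9/8}[X]_v\le C\mu'_{\{j\}}[X]_v,
\]
because $m+1\ge9m/8$. The constants here and in Step 2 do not depend on $A$, and we take the larger one as $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kam}}

\textbf{\textit{Step 1: Parameter exclusion.}}
By \eqref{eq:start}, at the root $[X]\le C\eps^{5/8}\le\eps^{1/2}$. Put $\mathcal G_\varnothing=\mathcal Q$ and $p_\varnothing(q)=q$. Suppose that
\[
K_v=E_v+L_v(p_v)+X_v
\]
has been defined for $q\in\mathcal G_v$. Let $\mathcal G_{v\nu}$ be the set of $q\in\mathcal G_v$ for which $p_v(q)$ is nonresonant at $v$, and define $K_{v\nu}$ on this set by Lemma \ref{lem:step}. By \eqref{eq:step} and \eqref{eq:scales}, $|p_v(q)-q|\le C\eps^{1/(30d)}$. So $p_v$ stays in $\mathcal D$.

Let $\varrho_n=\Lambda^{-B-1}$ at depth $n$. We claim that $(p_v,X_v)$ extends holomorphically to the complex ball of radius $\varrho_n$ about each $q_*\in\mathcal G_v$, with $[X_v]_v\le A^n\eps^{1/2}$. We also claim that $p_v(q)-q$ has Lipschitz constant at most $\frac12-2^{-n-1}$, both on each such ball and on $\mathcal G_v$.

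Both claims hold at the root. Assume them at $v$, and let $q_*\in\mathcal G_{v\nu}$. On the ball about $q_*$ we have $|p_v(q)-p_v(q_*)|\le2\varrho_n\le\Lambda^{-B}$. So Lemma \ref{lem:step} provides a holomorphic extension, which agrees with the definition above at the points of $\mathcal G_{v\nu}$. The increment $p_{v\nu}-p_v$ is bounded by $s^{1/10}$ on this ball. On the ball of radius $\varrho_n/2\ge\varrho_{n+1}$, its Lipschitz constant is therefore at most
\[
Cs^{1/10}/\varrho_n\le Cs^{3/40}\le2^{-n-2}.
\]
For two points of $\mathcal G_{v\nu}$ that are more than $\varrho_n/2$ apart, the same Lipschitz bound follows from the bound on the increment itself. This proves the claims.

It follows that $p_v$ is injective on $\mathcal G_v$, with a $2$-Lipschitz inverse. By Lemma \ref{lem:res}, the set $\mathcal G=\bigcap_v\mathcal G_v$ satisfies
\[
|\mathcal Q\setminus\mathcal G|\le\sum_{n\geq0}3^n4^d(C\eps^\kappa)^{n+1}\le C\eps^\kappa.
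\]
Fix $q\in\mathcal G$ for the rest of the proof.

\textbf{\textit{Step 2: The spectrum.}}
The nonempty compact set $\sigma(K_v)$ has diameter at most $C^{n+1}s$. It is the union of the three sets $\sigma(K_{v\nu})$, which are at least $s/(2\Lambda)$ apart. The diameters tend to zero uniformly in the depth. Hence $\Sigma$ is homeomorphic to $\{-1,0,1\}^{\mathbb N}$, and is a Cantor set.

Let $\vartheta=\sqrt2-1$, so that $2\vartheta+\vartheta^2=1$. Define a probability measure on $\Sigma$ by giving the child $v\nu$ the fraction $\vartheta^{2-|\nu|}$ of the mass of $v$. For $N\ge3$, stop each branch at the first node with $\min_iN_i\ge N$. At such a node all $N_i$ lie in $\{N,N+1\}$, and the depth is at most $dN$. This divides $\Sigma$ into pieces of mass comparable to $\vartheta^{dN}$, so their number is comparable to $\vartheta^{-dN}$.

The pieces have diameter at most $(C\eps)^N$, which gives the upper bound in \eqref{eq:dim2}. They are at least $\frac12\eps^{(1+\kappa d)N}$ apart. The mass distribution principle then gives the lower bound.

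\textbf{\textit{Step 3: Absence of eigenvalues.}}
Suppose that $\psi_0$ is a normalized eigenvector of $K_\eta$. Its eigenvalue determines a branch $v_0,v_1,\dots$ of the tree. Let $\widetilde U_n$ be the isometries of Lemma \ref{lem:step} along this branch. There are unit vectors $\psi_n$ with $\psi_n=\widetilde U_n\psi_{n+1}$.

The parameters $p_{v_n}$ converge geometrically to some $(a^\infty,r^\infty)\in\mathcal D$. Let $U_n$ be the one-variable isometries $U$ of Lemma \ref{lem:step} along the branch, evaluated at $r^\infty$. By \eqref{eq:step} and Cauchy's estimate, $\sum_n\|\widetilde U_n-U_n\|_\op<\infty$. Choose $n$ such that the tail of this series from $n$ on is less than $1/2$. For every $k>n$, the unit vector $U_0\cdots U_{n-1}\psi_n$ is then within $1/2$ of $U_0\cdots U_{k-1}\psi_k$. So the decreasing closed subspaces $\operatorname{Ran}(U_0\cdots U_{k-1})$ have a common unit vector $\phi$.

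Let $I$ be the word $I_1$ at $v_k$. By \eqref{eq:total},
\[
\big\|\big((S+\eps r_1^\infty W)^{(1)}-e_I\big)\phi\big\|\le2|\tau_I|.
\]
The right side tends to zero as $k\to\infty$. Hence $\phi$ is an eigenvector of $(S+\eps r_1^\infty W)^{(1)}$, and its restriction to some line is an eigenvector of $S+\eps r_1^\infty W$ in $\ell^2(\Z)$. The sign of $r_1^\infty$ can be removed by a diagonal unitary. This contradicts Theorem \ref{thm:DG}.

\textbf{\textit{Step 4: Transport.}}
Carry $\hat x$ along the tree by evaluating it at the left site of each marked cluster. At depth $n$ this gives a function $\hat x_v$ with Lipschitz constant at most $C5^n$. A monomial of degree $k$ moves a site by at most $2k+1\le3\eps^{-\chi(k)}$. So $\|[\hat x_v,Y]\|_\op\le C5^n\|Y\|$ for $Y\in\B_d$, and hence
\[
\|\hat x_v\widetilde U_\nu-\widetilde U_\nu\hat x_{v\nu}\|_\op\le C^{n+1},\qquad\|[\hat x_v,K_v]\|_\op\le C^{n+1}s.
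\]
We decompose $e^{-iTK}$ over the $3^n$ nodes of depth $n$. Duhamel's formula and \eqref{eq:scales} give
\[
\|[\hat x,e^{-iTK}]\|_\op\le C^{n+1}\big(1+|T|\eps^{(n+1)/(3d)}\big).
\]
It remains to take the least $n$ for which the bracket is at most $2$.\qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:comb}}\label{sec:proof}

At large coupling the spectrum concentrates near finitely many levels. We show that near each level the operator is unitarily equivalent to a family as in Theorem \ref{thm:kam}.

\subsection{The vertex matrix}
Let $H$ denote $H_\omega/\lambda$ or $H(\Gamma_\omega)$. Both are described by an operator on $\ell^2(\Z^d)$ of the form
\[
\M(z)=\varphi_{\omega(x)}(z)-\lambda^{-1}\sum_jw_j(z)\Delta_j.
\]
In the discrete case, $\varphi_c(z)=z-f(c)$ and $w_j=t_j$, so that $\M(z)=z-H$. For the comb we put $z=k^2$ and
\[
\varphi_c(z)=k\tan kL_c-\frac{2k}\lambda\sum_j\cot k\ell_j,\qquad w_j(z)=-\frac{k}{\sin k\ell_j}.
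\]
Take a continuous solution of $-\psi''=z\psi$ on the edges, with Neumann conditions at the free ends. Then $\lambda\M(z)$ maps its values on $\Z^d$ to the sums of its outgoing derivatives.

Let $\iota$ be the identity in the discrete case, and $\sqrt\lambda$ times evaluation on $\Z^d$ for the comb. Suppose that $\M(z)$ is invertible and, for the comb, that all $\sin k\ell_j$ and $\cos kL_c$ are nonzero. Then $z\notin\sigma(H)$ and
\begin{equation}\label{eq:krein}
\iota(z-H)^{-1}\iota^*=\M(z)^{-1}.
\end{equation}
For the comb this is Krein's resolvent formula (see, e.g., \cite{BGP08}), with $\iota$ regarded as a bounded map on the form domain. If Dirichlet conditions are imposed at some lattice vertices, the same holds with the corresponding rows and columns of $\M$ deleted.

A \emph{level of type $c$} is the number $z_*=f(c)$ in the discrete case, or a point $z_*=k^2\in Z$ with $\sin kL_c=0$ for the comb. The operator $\M(z)$ is invertible as soon as $\min_c|\varphi_c(z)|>C/\lambda$. So $\sigma(H)$ lies within $C/\lambda$ of the levels in the discrete case, and the same is true of $\sigma(H)\cap\mathcal I\setminus F$ for the comb. By regularity, $F$ is disjoint from $Z$. Each point of $F$ is an eigenvalue of infinite multiplicity, with eigenfunctions that are odd on a pair of dangling edges at one vertex. It is therefore enough to study $H$ near one level.

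\subsection{Reduction near a level}
Fix a point of $\mathcal P$ and a level $z_*$ of type $c$. We work in a small complex neighborhood of this point, and with $z$ in a small closed disc $\mathbb D$ about the level. There, for large $\lambda$, all $\varphi_{c'}$ and $w_j$ are holomorphic and bounded. The $\varphi_{c'}$ with $c'\ne c$ are bounded away from zero. The function $\varphi_c$ has a single zero $z_0=z_*+O(1/\lambda)$, and
\[
\varphi_c'(z_0)=\varphi_*+O(1/\lambda),\qquad\text{where }\varphi_*=1\text{ or }\varphi_*=L_c/2.
\]

The sites of type $c$ form a product set. By (F), we may identify it with $\Z^d$, with bonds labeled by some $\eta\in\Omega^d$. In direction $j$, the original lattice is the subdivision of $\eta^j$ with $m_j=m(c_j)$. Let $V$ be the inclusion of $\ell^2$ of these sites in $\ell^2(\Z^d)$. For $i=0,1$ set
\[
M_i=\frac1{2\pi\mathrm i}\oint_{\partial\mathbb D}(z-z_0)^i\,V^\top\M(z)^{-1}V\,dz,\qquad K=z_0+M_0^{-1/2}M_1M_0^{-1/2}.
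\]
Let $c^j$ be $c$ with its $j$th letter changed. Let $g_j\ne0$ be the value of $\varphi_{c^j}(z_*)$ at $\lambda=\infty$.

\begin{lem}\label{lem:initial}
Let $\eps=\lambda_1/\lambda$, where $\lambda_1$ is a sufficiently large constant. Then $K$ has the form required in Theorem \ref{thm:kam}, including \eqref{eq:start}, with
\begin{equation}\label{eq:param}
r_j=\frac{w_j(z_*)}{\lambda_1g_j},\qquad a_j=\frac{g_jr_j^{m_j}}{\varphi_*}.
\end{equation}
For real parameters, $K$ is unitarily equivalent to the part of $H$ in $\mathbb D$.
\end{lem}

\begin{proof}
\textbf{\textit{Step 1: Expansion in walks.}}
Expand $\M^{-1}$ in powers of its off-diagonal part. This writes $M_i$ as a sum over walks in $\Z^d$ between sites of type $c$, with prescribed types at the visited sites. The walks of length $k$ have coefficients of total modulus at most $C(C/\lambda)^k$. The trivial walk contributes $1/\varphi_c'(z_0)$ to $M_0$ and nothing to $M_1$.

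The operator of a walk is the tensor product of the site walks given by its $d$ coordinate projections. Their lengths $k_j$ sum to $k$. By Lemma \ref{lem:walk}, the $j$th factor is the identity or has norm at most $\eps^{m_j-k_j}$. Put $s_j=\eps^{m_j}$ and
\[
\|Y\|_*=\sum_J\|Y_J\|\prod_{j\in J}s_j^{-1}.
\]
Like $|\cdot|$, this norm is submultiplicative up to a constant. A walk of length $k\ge1$ has $\|\cdot\|_*\le C\eps^{-k}$ and $\|\cdot\|\le\eps^{1-k}$. Hence, with $C$ independent of $\lambda_1$,
\[
\|M_0-1/\varphi_c'(z_0)\|_*+\|M_1\|_*\le C/\lambda_1,\qquad
\|M_0-1/\varphi_c'(z_0)\|+\|M_1\|\le C\eps.
\]
Fix $\lambda_1$ so large that $|r_j|<r_0$ and that the binomial series for $M_0^{-1/2}$ converges in $\|\cdot\|_*$. Then $\|M_0^{-1/2}\|_*\le C$ and $\|K-z_0\|_*\le C$. This is the second bound in \eqref{eq:start}.

\textbf{\textit{Step 2: The one-variable terms.}}
A walk whose $j$th factor is the identity does not contribute to $(M_1)_{\{j\}}$. Among the other walks, those that move in a second direction or fall under case (3) of Lemma \ref{lem:walk} have norm at most $\eps^{m_j+1-k}$. Their total contribution is $O(\eps s_j)$. This leaves the straight walks in direction $j$, of length $k\in\{m_j,m_j+1\}$. By the residue theorem their coefficients are
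\[
\varphi_c'(z_0)^{-2}\,(w_j(z_0)/\lambda)^k\,\varphi_{c^j}(z_0)^{1-k}.
\]

Now decompose the three factors of $M_0^{-1/2}M_1M_0^{-1/2}$ into components. A product of components contributes to $K_{\{j\}}$ only if one of them involves $j$. If an outer factor involves $j$, the product is $O(\eps s_j)$, since $\|M_1\|\le C\eps$. The same bound holds if the middle factor involves $j$ and some factor involves another direction. Since $(M_0^{-1/2})_\varnothing^2=\varphi_*+O(\eps)$, we obtain
\[
K_{\{j\}}=\varphi_*(M_1)_{\{j\}}+O(\eps s_j)=\eps^{m_j}a_j(S+\eps r_jW)+O(\eps s_j).
\]
This is the first bound in \eqref{eq:start}. Symmetry, holomorphy and reality are clear from the formulas.

\textbf{\textit{Step 3: Unitary equivalence.}}
For real parameters, let $P$ be the spectral projection of $H$ for $\mathbb D$, and let $\Psi=(V^\top\iota P)^*$. By \eqref{eq:krein}, $M_i=\Psi^*(H-z_0)^i\Psi$. So $\Theta=\Psi M_0^{-1/2}$ is an isometry into $\operatorname{Ran}P$, and $\Theta^*H\Theta=K$.

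Suppose that $\psi\in\operatorname{Ran}P$ is orthogonal to the range of $\Theta$. Then $\psi$ vanishes at all sites of type $c$. Let $H^D$ be the operator with Dirichlet conditions at these sites. The vector $\psi$ lies in its domain, and
\[
\|(H^D-z_0)\psi\|\le\|(H-z_0)\psi\|\le(C/\lambda)\|\psi\|.
\]
But $H^D$ has no spectrum in $\mathbb D$, because its vertex matrix contains only the $\varphi_{c'}$ with $c'\neq c$. Hence $\psi=0$, and $\Theta$ is onto.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:comb}]
In the discrete case we vary $t_j$ and $f(c^j)$ for $j=1,\dots,d$, and freeze the other parameters. For the comb we vary $\ell_j$ and $L_{c^j}$. In both cases $z_*$ and $\varphi_*$ stay fixed, and $(w_j(z_*),g_j)$ equals
\[
\big(t_j,\ f(c)-f(c^j)\big)\qquad\text{or}\qquad\big(-k/\sin k\ell_j,\ k\tan kL_{c^j}\big),\quad k=\sqrt{z_*}.
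\]
These are local analytic coordinates, since $\cos k\ell_j\ne0$. The map \eqref{eq:param} from $(w,g)$ to $(a,r)$ is invertible. So $(a,r)$ and the frozen parameters form local analytic coordinates that do not depend on $\lambda$.

By Lemma \ref{lem:initial}, Theorem \ref{thm:kam} applies on a small cube in the coordinates $(a,r)$, uniformly in the frozen parameters. The good set is Borel in all the parameters, because it is defined by countably many strict inequalities between continuous functions. We apply Fubini's theorem, cover $\mathcal P$ by finitely many neighborhoods, and sum over the finitely many levels. The exceptional set has measure at most $C\lambda^{-\kappa}$.

Outside this set, $\Sigma$ is a finite disjoint union of Cantor sets that satisfy \eqref{eq:dim2} and contain no eigenvalues. If $\kappa d<\delta$ and $\lambda$ is large, \eqref{eq:dim} follows. The dimension is less than one, so $\Sigma$ has measure zero, and the spectrum on $\Sigma$ is purely singular continuous. Halving $\kappa$ removes the constant from the measure bound.

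For part (4) of Theorem \ref{thm:main}, write $e^{-iTH_\omega}$ as the sum of $\Theta e^{-i\lambda TK}\Theta^*$ over the $2^d$ levels. The restriction $\hat x$ of a coordinate $x_j$ to the sites of type $c$ is $3$-Lipschitz. The operator $x_j\Theta-\Theta\hat x$ is bounded by $C$, because $P$ has exponentially decaying entries and $\|M_0^{-1/2}\|\le C$. The last claim of Theorem \ref{thm:kam} now gives $\|[x_j,e^{-iTH_\omega}]\|_\op\le C(1+|T|)^{C/\log\lambda}$. Applying this to $\delta_0$ completes the proof.
\end{proof}

\section{Example and discussion -- the square Fibonacci tiling}\label{sec:ex}

Let $d=2$, and let $v_j(x_j)\in\{0,1\}$ be the indicator of $\omega^j_{x_j}=\la$. Up to an additive constant, \eqref{eq:H} reads
\[
H_\omega=t_1\Delta_1+t_2\Delta_2+\lambda\big(f_1v_1(x_1)+f_2v_2(x_2)+f_{12}\,v_1(x_1)v_2(x_2)\big).
\]
The separable square Fibonacci Hamiltonian has $f_{12}=0$. In Theorem \ref{thm:main} the product term may be as large as the other two.

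Near the level of type $(\la,\la)$, Lemma \ref{lem:initial} shows that, up to a constant, $H_\omega$ is to leading order
\[
\sum_{j=1,2}t_j(S+\rho_jW)^{(j)},\qquad\rho_j=\frac{t_j}{\lambda(f_j+f_{12})}.
\]
So the first effect of $f_{12}$ is to change the coupling constants of the two chains. Along each branch of the tree these constants converge, and the remaining non-separable terms vanish in the limit.

The example also shows what the method leaves open. The leading energies are $\nu_1t_1+\nu_2t_2$ with $\nu_j\in\{-1,0,1\}$. If $|t_1|=|t_2|$, some of them coincide and the root is resonant. Exactly isotropic hopping therefore belongs to the exceptional set, although the theorem covers most parameters in any fixed small neighborhood of it. We do not know whether the conclusions hold for almost every parameter, or whether resonances can create intervals of spectrum. For the comb, we make no claim near the energies with $\sin k\ell_j=0$. Finally, the components $X_J$ rely on the product structure of the tiling, so the argument does not apply to the Penrose tiling.

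\end{document}
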